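# Classifying spaces detect maps of finite spectra

Claude

*Autonomous unpublished manuscript*

**Abstract.** Freyd's generating hypothesis asserts that a map $f\colon X\to Y$ of finite spectra is null if $X^*(\mathrm{pt})\to Y^*(\mathrm{pt})$ is zero. We prove this statement with the point replaced by $BU$, or by $\Omega^\infty\mathbb S$. For every finite group $G$ we prove that Bohmann's equivariant generating hypothesis, which is false as stated, holds in its strong form once subgroups of $G$ are replaced by homomorphisms from finite groups to $G$. We construct a functor from pointed spaces to spectra that recovers the $p$-completion of a finite spectrum from its zeroth space. Finally, we disprove Bohmann's conjecture, integrally and rationally, for all compact Lie groups of positive dimension.

## 1. Introduction

### Previous results

Freyd [Fr] conjectured that $\pi_*$ is faithful on finite spectra, and showed that it would then be fully faithful as a functor to $\pi_*\mathbb S$-modules. The conjecture is open; see [Ho] for its consequences. The main positive result is due to Devinatz [De]: at an odd prime, a map from a finite spectrum to $\mathbb S$ that is zero on $\pi_*$ becomes null after $L_1$-localization.

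Bohmann [Bo] conjectured that, for a compact Lie group $G$, the groups $\pi_*^H$ for closed $H\le G$ detect maps of finite $G$-spectra. She proved that faithfulness implies fullness for finite $G$. She disproved the rational version for $G=S^1$ and suggested that it fails for every infinite $G$. The rational version holds for finite $G$, by Greenlees and May [GM, Appendix A].

Several forms of the hypothesis have since been disproved. Ma, Shi, Xu and Zhang [MSXZ] disproved Bohmann's conjecture for every nontrivial finite group, even with $RO(H)$-gradings. They also showed that homotopy Mackey functors do not classify finite $G$-spectra. The $K(n)$-local analogue [Ba] and the algebraic and $\mathbb C$-motivic analogues [MX] are false as well.

### New results

For a space $B$ and a spectrum $X$, write $X^{-k}(B)=[\Sigma^{k}\Sigma^\infty B_+,X]$.

**Theorem A.** *Let $f\colon X\to Y$ be a nonzero map of finite spectra. For every sufficiently large $k$, the map $f_*\colon X^{-k}(B)\to Y^{-k}(B)$ is nonzero*

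1. *for $B=BP$, where $P$ is some group of prime power order;*
2. *for $B=B\Sigma_n$ for some $n$, and for $B=\Omega^\infty\mathbb S$;*
3. *for some complex Grassmannian $B=\mathrm{Gr}_n(\mathbb C^m)$, and for $B=BU$.*

Thus the single space $BU$ detects all maps of finite spectra, with no restriction on the target, the prime or the chromatic height. By (3), Freyd's hypothesis is equivalent to its special case in which the source is the suspension spectrum of a complex Grassmannian.

The finiteness of $Y$ is essential. The nonzero map $\mathbb S/p\to\Sigma H\mathbb Z$ is not detected by $BU$, whose cohomology is torsion free.

Now let $G$ be finite. For a homomorphism $\alpha\colon K\to G$ from a finite group, and a $G$-spectrum $X$, put
$$\pi_*^\alpha X=\pi_*^K(\alpha^*X).$$
This homology theory is represented by $Z_\alpha=\alpha_*\mathbb S$, where $\alpha_*$ is right adjoint to $\alpha^*$. That is, $\pi_*^\alpha X=\pi_*^G(Z_\alpha\wedge X)$. Let $\mathcal O_G$ be the graded category whose objects are the homomorphisms $\alpha$ and whose morphisms are the stable operations $[Z_\alpha,Z_\beta]^G_*$. The groups $\pi_*^\alpha X$ form an $\mathcal O_G$-module $\Pi(X)$. Its restriction to injective $\alpha$ is the invariant in Bohmann's conjecture.

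**Theorem B.** *Let $G$ be a finite group and let $X,Y$ be finite $G$-spectra.*

1. *A map $f\colon X\to Y$ is null if and only if $\pi_*^\alpha f=0$ for all $\alpha$.*
2. *The map $[X,Y]^G\to\operatorname{Hom}_{\mathcal O_G}(\Pi X,\Pi Y)$ is bijective. In particular, $\Pi X$ determines $X$.*

Bousfield and Kuhn [Bou, Ku] showed that the localizations $L_{K(n)}$ and $L_{T(n)}$, for $n\geq1$, factor through $\Omega^\infty$. On finite spectra, $p$-completion itself does.

**Theorem C.** *For each prime $p$ there is a functor $\Xi$ from pointed spaces to spectra, with an equivalence*
$$\Xi(\Omega^\infty X)\simeq X^\wedge_p$$
*natural in the finite spectrum $X$. Consequently, for finite spectra $X,Y$ and any $m\geq 0$:*

1. *a map $f\colon X\to Y$ is null if the map of spaces $\Omega^m\Omega^\infty f$ is null;*
2. *if $\Omega^m\Omega^\infty X\simeq\Omega^m\Omega^\infty Y$ as spaces, then $X^\wedge_p\simeq Y^\wedge_p$ for every $p$.*

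The last theorem treats the groups not covered by [MSXZ].

**Theorem D.** *Let $G$ be a compact Lie group of positive dimension. There is a nonzero map of finite $G$-spectra that is zero on $\pi_W^H$ for every closed $H\le G$ and every $W\in RO(H)$. There is also such a map of finite rational $G$-spectra.*

With [MSXZ] and [GM], this shows that Bohmann's conjecture fails for every nontrivial compact Lie group, and that its rational version holds exactly for finite groups.

Freyd's original conjecture is neither proved nor disproved here.

### Method

The main step (§3) shows that, up to suspension, a finite complex is a stable retract of a limit of classifying spaces of finite $p$-groups. This is a pro-$p$ relative of the Kan–Thurston theorem [KT]. It uses the idea of the stable splitting of polyhedral products [BBCG]. The tom Dieck splitting and the Segal conjecture then turn homology classes of these classifying spaces into cohomology classes.

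The reduction to $p$-groups follows May and McClure [MM]. The fullness proof adapts the strategy of Freyd and Bohmann. The weight count in §7 is the one Quillen used for $GL_n(\mathbb F_q)$ [Qu].

## 2. Conventions and quoted results

We work in $\infty$-categories and omit $\Sigma^\infty$. All $G$-spectra are genuine, *finite* means compact, and $D$ denotes the dual. We write $\mathrm{Sp}^{BG}$ for spectra with $G$-action. Ordinary spectra are regarded as $G$-spectra by inflation.

An element of an abelian group $M$ is *nonzero at $p$* if it is nonzero in $M_{(p)}$. Every nonzero element is nonzero at some prime. If $M$ is finitely generated, the condition is equivalent to being nonzero in $M\otimes\mathbb Z_p$, and to being nonzero in some $M/p^s$. For finite $G$, the homotopy groups of finite $G$-spectra are finitely generated.

A finite $G$-spectrum is *free* if it lies in the thick subcategory generated by $G_+$. Free finite $G$-spectra are closed under duality and under smashing with finite $G$-spectra. For finite $G$ and free $A$, the Adams isomorphism gives $A^G\simeq A_{hG}$.

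We use four known theorems.

**(2.1) The Segal conjecture** (Carlsson [Ca]). For a finite $p$-group $Q$ and a finite $Q$-spectrum $Y$, the map $Y^Q\to Y^{hQ}$ is an equivalence after $p$-completion. Hence, if $EQ^{(m)}$ are finite skeleta of $EQ$,
$$\pi_n^Q(Y)\otimes\mathbb Z_p\cong\lim_m\ \pi_n^Q\big(D(EQ^{(m)}_+)\wedge Y\big)\otimes\mathbb Z_p .$$

**(2.2) The tom Dieck splitting** [LMS, Ch. V]. For a finite group $K$ and a pointed $K$-complex $C$, there is a natural equivalence
$$(\Sigma^\infty C)^K\simeq\bigvee_{(H)}\Sigma^\infty (C^H)_{hW_KH}.$$
The summand $H=1$ is included by the transfer $Y_{hK}\simeq(EK_+\wedge Y)^K\to Y^K$. This transfer is defined and natural for all $K$-spectra $Y$.

**(2.3) Dress's idempotents** [Dr]. Let $O^p(N)$ be the smallest normal subgroup of a finite group $N$ whose quotient is a $p$-group. If $H\le N$ and $O^p(H)=H$, the $p$-local Burnside ring of $N$ contains an idempotent whose mark at $J$ is $1$ if $O^p(J)$ is conjugate to $H$, and $0$ otherwise.

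**(2.4)** (Lorensen [Lo, Theorem 2.6].) The map from a finitely generated right-angled Artin group to its pro-$p$ completion induces an isomorphism on cohomology with coefficients in $\mathbb F_p$.

We also need an elementary lemma.

**Lemma 2.5.** *Let $\{C_i\}$ be a uniformly bounded below tower of spectra whose mod $p$ homology is finite in each degree. Then $H_*(\lim C_i;\mathbb F_p)=\lim H_*(C_i;\mathbb F_p)$.*

*Suppose also that $C$ is bounded below, that $C$ and the $C_i$ have finitely generated homotopy groups, and that a map $C\to\lim C_i$ induces $\operatorname{colim}H^*(C_i;\mathbb F_p)\cong H^*(C;\mathbb F_p)$. Then $\pi_nC\otimes\mathbb Z_p\cong\lim(\pi_nC_i\otimes\mathbb Z_p)$.*

*Proof.* Since $H\mathbb F_p$ has finite skeleta, smashing with it commutes with uniformly bounded below products. Towers of finitely generated $\mathbb Z_p$-modules have no $\lim^1$. This proves the first claim. For the second, $C^\wedge_p\to\lim (C_i)^\wedge_p$ is a mod $p$ homology isomorphism of bounded below $p$-complete spectra, so it is an equivalence. ∎

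## 3. Approximating finite complexes by finite $p$-groups

**Proposition 3.1.** *Let $Q$ be a finite group, $C$ a finite pointed $Q$-CW complex, and $p$ a prime. There is a group $\Gamma$ with a finite classifying space, and an action of $Q$ on $\Gamma$ by automorphisms, such that:*

1. *$\Sigma C$ is a retract of $B\Gamma_+$ in $\mathrm{Sp}^{BQ}$;*
2. *there are characteristic subgroups $\Gamma_1\supseteq\Gamma_2\supseteq\cdots$ such that each $P_i=\Gamma/\Gamma_i$ is a finite $p$-group and $\operatorname{colim}H^*(P_i;\mathbb F_p)\cong H^*(\Gamma;\mathbb F_p)$.*

*Proof.* Choose a finite simplicial complex $L$ with simplicial $Q$-action that is $Q$-homotopy equivalent to $C$. After barycentric subdivision, $L$ is a flag complex. Let $V$ be its vertex set, and let $\mathcal L$ be its poset of simplices, including the empty simplex.

For a map $u\colon U_0\to U_1$ of spaces or of spectra, define
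$$\operatorname{Pol}(u)=\operatorname*{colim}_{\sigma\in\mathcal L}\ \bigotimes_{v\in\sigma}U_1\otimes\bigotimes_{v\in V\smallsetminus\sigma}U_0 ,$$
where $\otimes$ is the cartesian or the smash product. The group $Q$ acts by permuting factors and simplices. So $\operatorname{Pol}$ is a functor from arrows to objects with $Q$-action. It commutes with $\Sigma^\infty_+$, which is symmetric monoidal and preserves colimits. For a CW pair it is the polyhedral product $\bigcup_\sigma U_1^\sigma\times U_0^{V\smallsetminus\sigma}$.

The space $\operatorname{Pol}(\{1\}\to S^1)$ is the Salvetti complex of the right-angled Artin group $A_L$. It is aspherical because $L$ is flag [CD]. Its preimage under the $p$th power map of the torus $(S^1)^V$ is $\operatorname{Pol}(C_p\to S^1)$. This finite complex is therefore a classifying space for
$$\Gamma=\ker\big(A_L\to(\mathbb Z/p)^V\big).$$
The point $(1,\dots,1)$ is fixed by $Q$. Thus $Q$ acts on $\Gamma$, and $\operatorname{Pol}(C_p\to S^1)\simeq B\Gamma$ as spaces with $Q$-action.

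(1) The pointed map $C_p\to S^1$ is null. So the arrow of spectra $(C_p)_+\to S^1_+$ is the direct sum of $\mathrm{id}_{\mathbb S}$, the arrow $0\to\Sigma\mathbb S$, and $p-1$ copies of $\mathbb S\to0$. Functors preserve retracts, so $\operatorname{Pol}(\mathbb S\to0)$ is a retract of $B\Gamma_+$ in $\mathrm{Sp}^{BQ}$.

The diagram defining $\operatorname{Pol}(\mathbb S\to0)$ has value $\mathbb S$ at the empty simplex and $0$ elsewhere. The constant diagram $\mathbb S$ maps to it. The fibre is constant on the nonempty simplices and zero at the empty one, so its colimit is $|L|_+$. Hence, equivariantly,
$$\operatorname{Pol}(\mathbb S\to0)\simeq\operatorname{cofib}(|L|_+\to\mathbb S)\simeq\Sigma C .$$

(2) The $A_L$-module $\mathbb F_p[A_L/\Gamma]$ has a finite filtration with trivial quotients. By (2.4) and the five lemma, $A_L$ and its pro-$p$ completion have the same cohomology with coefficients in this module. Since $\Gamma$ is normal of $p$-power index, its closure in that completion is its own pro-$p$ completion. By Shapiro's lemma, $\Gamma$ and its pro-$p$ completion have the same mod $p$ cohomology.

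Let $\Gamma_i$ be the intersection of the normal subgroups of $\Gamma$ of index dividing $p^i$. There are finitely many of these, since $\Gamma$ is finitely generated. Then $\lim P_i$ is the pro-$p$ completion, and (2) follows. ∎

## 4. Faithfulness

**Proposition 4.1.** *Let $Q$ be a finite $p$-group, and let $f\colon X\to Y$ be a map of finite $Q$-spectra that is nonzero at $p$. For every sufficiently large $k$ there are a finite $p$-group $K$, a surjection $\beta\colon K\to Q$, and a class $x\in\pi_k\big((\beta^*X)_{hK}\big)$ such that the transfer of $f_*x$ in $\pi_k^K(\beta^*Y)$ is nonzero at $p$.*

*Proof.* We first note the following fact.

$(*)$ For all large $l$, a given free finite $Q$-spectrum is a retract of $\Sigma^{-l}C$ for some finite pointed $Q$-complex $C$.

Indeed, it is a retract of a $Q$-spectrum built from finitely many cells $\Sigma^nQ_+$. The attaching map of such a cell is a nonequivariant stable homotopy class, and so is realized by a map of spaces after enough suspensions.

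Apply (2.1) to $DX\wedge Y$. For some $m$, the composite $EQ^{(m)}_+\wedge X\to X\to Y$ is nonzero at $p$. Put $A=D(EQ^{(m)}_+\wedge X)$, a free finite $Q$-spectrum. The projection to $X$ defines a class $u\in\pi_0^Q(A\wedge X)$ such that $f_*u$ is nonzero at $p$.

Let $k$ be large. By $(*)$ and Proposition 3.1 there is a split monomorphism $\Sigma^kA\to B\Gamma_+$ in $\mathrm{Sp}^{BQ}$. Let $K_i=P_i\rtimes Q$, with projection $\beta_i$ to $Q$. For a finite $Q$-spectrum $T$, define $t_i$ to be the composite
$$\begin{aligned}
\pi_0^Q(A\wedge T)\cong\pi_0(A\wedge T)_{hQ}&\xrightarrow{(a)}\pi_k(B\Gamma_+\wedge T)_{hQ}\\
&\xrightarrow{(b)}\pi_k(BP_{i+}\wedge T)_{hQ}=\pi_k(\beta_i^*T)_{hK_i}
\xrightarrow{(c)}\pi_k^{K_i}(\beta_i^*T),
\end{aligned}$$
where $(c)$ is the transfer. The map $t_i$ is natural in $T$.

Suppose $T$ is free and $z\in\pi_0^Q(A\wedge T)$ is nonzero at $p$. We claim that $t_i(z)$ is nonzero at $p$ for large $i$.

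- The map $(a)$ is split injective.
- The spectral sequences $H^*(Q;H^*P_i\otimes H^*T)\Rightarrow H^*((BP_{i+}\wedge T)_{hQ})$, with mod $p$ coefficients, have as colimit the corresponding spectral sequence for $\Gamma$. By Lemma 2.5, an element that is nonzero at $p$ stays so under $(b)$ for large $i$.
- By $(*)$, $\beta_i^*T$ is a retract of a shifted suspension spectrum. So $(c)$ is injective, by (2.2).

This proves the claim.

Now apply (2.1) to $A\wedge Y$. For large $m'$, the map $g\colon Y\to T=D(EQ^{(m')}_+)\wedge Y$ takes $f_*u$ to a class that is nonzero at $p$. Since $T$ is free, $t_i(g_*f_*u)=g_*f_*t_i(u)$ is nonzero at $p$ for some $i$. Hence so is $f_*t_i(u)$. Take $K=K_i$, and let $x$ be the image of $u$ under $(a)$ and $(b)$. ∎

**Lemma 4.2.** *(a) Let $N$ be a finite group and $H=O^p(N)$. For $N$-spectra $Y$, the map $Y^N\to(\Phi^HY)^{N/H}$ has a natural section after localization at $p$.*

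*(b) Let $G$ be a finite group, and let $z\in\pi_n^GY$ be nonzero at $p$. There is a subgroup $N\le G$ such that, with $H=O^p(N)$, the class $\Phi^H\mathrm{res}_Nz\in\pi_n^{N/H}(\Phi^HY)$ is nonzero at $p$.*

*Proof.* (a) A subgroup $J\le N$ satisfies $O^p(J)=H$ if and only if $J\supseteq H$. Let $e$ be the idempotent of (2.3), and let $\mathcal F$ be the family of subgroups not containing $H$. Checking on geometric fixed points shows that $e\mathbb S_{(p)}\simeq\widetilde E\mathcal F_{(p)}$. So the map in question is $p$-locally the projection onto the summand defined by $e$.

(b) Choose $N$ minimal such that $\mathrm{res}_Nz$ is nonzero at $p$. The element $1-e$ has mark $0$ at $N$. It is therefore a $\mathbb Z_{(p)}$-linear combination of classes $[N/J]$ with $J\neq N$. The class $[N/J]$ acts as $\mathrm{tr}_J^N\mathrm{res}_J^N$, so it kills $\mathrm{res}_Nz$ at $p$. Thus $e\cdot\mathrm{res}_Nz=\mathrm{res}_Nz\neq0$ at $p$. ∎

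**Proof of Theorem B(1).** Let $f\neq0$, and choose a prime $p$ at which $f$ is nonzero. Apply Lemma 4.2(b) to $f\in\pi_0^G(DX\wedge Y)$. We obtain $N\le G$, $H=O^p(N)$ and $Q=N/H$ such that the map $\Phi^Hf$ of finite $Q$-spectra is nonzero at $p$.

Proposition 4.1 gives a $p$-group $K'$, a map $\beta\colon K'\to Q$, and a class $x'\in\pi_k^{K'}(\beta^*\Phi^HX)$ whose image under $\Phi^Hf$ is nonzero at $p$. Put $K=K'\times_QN$, and let $\alpha\colon K\to N\le G$ be the projection. Then $H$ is normal in $K$, with $K/H=K'$ and $O^p(K)=H$. There is a natural equivalence $\Phi^H\alpha^*\simeq\beta^*\Phi^H$.

By Lemma 4.2(a), some multiple of $x'$ by an integer prime to $p$ equals $\Phi^Hx$ for a class $x\in\pi_k^K(\alpha^*X)$. Then $\Phi^H(f_*x)\neq0$, so $\pi_k^\alpha f\neq0$. ∎

## 5. Proof of Theorem A

Choose a prime $p$ at which $f$ is nonzero, and let $k$ be large. For a compact Lie group $K$, let $c\colon\pi_k^KY\to Y^{-k}(BK)$ be induced by the map from fixed points to homotopy fixed points. It is natural in $Y$ and commutes with restriction. By (2.1) we have the following criterion.

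$(\dagger)$ If the restriction of $y\in\pi_k^KY$ to a finite $p$-subgroup is nonzero at $p$, then $c(y)$ is nonzero on some finite subcomplex of $BK$.

**Part (1).** Proposition 4.1 with $Q=1$ gives a finite $p$-group $P$ and a class in $\pi_k(BP_+\wedge X)$ whose image in $\pi_k(BP_+\wedge Y)\subseteq\pi_k^PY$ is nonzero at $p$. Now apply $(\dagger)$.

**Part (2).** By Frucht's theorem [Fru], there is a finite simple graph $\Delta=(V,E)$ with $\operatorname{Aut}\Delta\cong P$. Regard its vertices and edges as subsets $s\subseteq V$ of size one and two. The group $H=\mathbb F_p^V$ acts faithfully by translations on
$$\Omega=\coprod_{s\in V\sqcup E}\mathbb F_p^{\,s}.$$
So $H\le\Sigma_n$, where $n=|\Omega|$. Let $H_s$ be the stabilizer of the points of the orbit $\mathbb F_p^{\,s}$.

The normalizer of $H$ permutes the orbits. It preserves their sizes and the inclusions among their stabilizers. A vertex $v$ lies on an edge $e$ exactly when $H_e\subset H_v$. We therefore get a homomorphism $W_{\Sigma_n}H\to\operatorname{Aut}\Delta$. It is split by the action of $\operatorname{Aut}\Delta$ on $\Omega$. Thus $P$ is a retract of $W_{\Sigma_n}H$.

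Let $\mathcal F$ be the family of $p$-subgroups of $\Sigma_n$. By (2.2) there are inclusions of summands
$$\pi_k(BP_+\wedge X)\subseteq\pi_k\big((BW_{\Sigma_n}H)_+\wedge X\big)\subseteq\pi_k^{\Sigma_n}(E\mathcal F_+\wedge X)\subseteq\pi_k^{\Sigma_n}X,$$
natural in $X$. So the class from part (1) gives $x\in\pi_k^{\Sigma_n}X$ such that $f_*x$ is nonzero at $p$ and lies in $\pi_k^{\Sigma_n}(E\mathcal F_+\wedge Y)$.

Let $R$ be a Sylow $p$-subgroup of $\Sigma_n$. The marks of $[\Sigma_n/R]$ at $p$-subgroups are prime to $p$. So this class acts invertibly on $E\mathcal F_+\wedge Y_{(p)}$. It acts as transfer composed with restriction, and therefore
$$\mathrm{res}_R(f_*x)\ \text{ is nonzero at }p. \tag{5.1}$$
By $(\dagger)$, $f_*c(x)\ne0$ in $Y^{-k}(B\Sigma_n)$.

The spectrum $B\Sigma_{n+}$ is a retract of $B\Sigma_{\infty+}$ [KP]. The latter is stably equivalent to a component of $\Omega^\infty\mathbb S$ with a disjoint basepoint, by the Barratt–Priddy–Quillen theorem [BP]. This proves (2).

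**Part (3).** Let $T\le U(n)$ be the diagonal torus, with normalizer $N=T\rtimes\Sigma_n$. Inflate $x$ to $N$, and regard the result as a $U(n)$-map $\Sigma^k(U(n)/N)_+\to X$. Precompose with the equivariant Becker–Gottlieb transfer $\mathbb S\to(U(n)/N)_+$. This gives a class $x'\in\pi_k^{U(n)}X$.

The space $(U(n)/N)^T$ is a single point. On $T$-fixed points, the Pontryagin–Thom map defining the transfer is the Pontryagin–Thom map of this point, which is $\Sigma_n$-homotopic to the identity. Hence $\Phi^T\mathrm{res}_Nx'=x$, and so $\Phi^T\mathrm{res}_N(f_*x')=f_*x$.

Write $Y=\Sigma^{-l}Y_0$ for a finite complex $Y_0$. Represent $\mathrm{res}_N(f_*x')$ by an $N$-map $S^W\wedge S^{k+l}\to S^W\wedge Y_0$. For large $r$, the torsion subgroup $T[p^r]$ has the same fixed vectors in $W$ as $T$. So the restriction of $f_*x'$ to the finite $p$-group $T[p^r]\rtimes R$ has geometric $T[p^r]$-fixed points $\mathrm{res}_R(f_*x)$.

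By (5.1) and $(\dagger)$, $f_*c(x')$ is nonzero on a finite subcomplex of $BU(n)$, and hence on some $\mathrm{Gr}_n(\mathbb C^m)$. Finally, $BU(n)_+$ is a stable retract of $BU_+$ [Sn]. ∎

## 6. Fullness

Fix a finite group $G$. A *test object* is a finite sum of shifts of the spectra $Z_\alpha$. Let $U$ and $Y$ be finite $G$-spectra. Theorem B(1), applied to maps $DU\to Y$, says the following.

**(6.1)** For each nonzero $z\in\pi_0^G(U\wedge Y)$ there is a map $v\colon U\to Z$ to a test object with $v_*z\neq0$.

We need a statement in the opposite direction.

**Lemma 6.2.** *Let $Z$ be a test object, $Y$ a finite $G$-spectrum, and $z\in\pi_0^G(Z\wedge Y)$ nonzero. There is a map $u\colon Z\to U$ with $U$ finite and $u_*z\ne0$.*

*Proof.* After projecting to a summand and shifting $Y$, we may assume $Z=Z_\alpha$ with $\alpha\colon K\to G$. Choose $p$ at which $z$ is nonzero. By Lemma 4.2(b) and (2.1), there are $N\le K$, with $H=O^p(N)$ and $Q=N/H$, and integers $m,s$, such that $z$ has nonzero image under
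$$(Z_\alpha\wedge Y)^G=(\alpha^*Y)^K\longrightarrow\Psi(Y):=\big(D(EQ^{(m)}_+)\wedge\Phi^H\alpha^*Y\big)^Q/p^s .$$
This is a natural transformation of exact functors in $Y$.

The assignment $U\mapsto(U\wedge-)^G$ is an equivalence from $G$-spectra to exact functors from finite $G$-spectra to spectra. So the transformation comes from a map $u\colon Z_\alpha\to U$, where $U$ represents $\Psi$. It remains to show that $U$ is finite.

The cells of $EQ^{(m)}$ exhibit $\Psi$ as a finite extension of shifts of the functor $Y\mapsto\Phi^JY/p^s$, where $J=\alpha(H)$. We have $O^p(J)=J$. By Lemma 4.2(a), this functor is a retract of $Y\mapsto Y^J/p^s$. The latter is represented by the finite $G$-spectrum $D(G/J_+)/p^s$. ∎

**Proof of Theorem B(2).** Injectivity is part (1). Let $\phi\colon\Pi X\to\Pi Y$ be a module map. It gives maps $\pi_0^G(Z\wedge X)\to\pi_0^G(Z\wedge Y)$ that are natural in the test object $Z$.

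*Step 1: for each $x\in\pi_0^G(Z\wedge X)$ there is a map $f\colon X\to Y$ with $f_*x=\phi(x)$.*

Regard $x$ as a map $DX\to Z$. The assertion is that $\phi(x)$ has zero image in the finitely generated group $\pi_0^G(\operatorname{cofib}(x)\wedge Y)$. Suppose the image is nonzero. Then it is not divisible by some positive integer $n$. So it stays nonzero when we replace $Y$ by $Y/n$ and $\phi$ by its composite with $\Pi Y\to\Pi(Y/n)$. We may therefore assume that $\pi_0^G(Z\wedge Y)$ is finite.

Combining finitely many maps from Lemma 6.2, we get a map $u\colon Z\to U$, with $U$ finite, that is injective on $\pi_0^G(Z\wedge Y)$. Then $u_*\phi(x)$ is not in the image of $(ux)_*$. So it has nonzero image in $\pi_0^G(\operatorname{cofib}(ux)\wedge Y)$.

The $G$-spectrum $\operatorname{cofib}(ux)$ is finite. By (6.1), this image survives under a map to some test object $Z'$. The composite
$$\theta\colon Z\to U\to\operatorname{cofib}(ux)\to Z'$$
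satisfies $\theta_*x=0$ and $\theta_*\phi(x)\neq0$. This contradicts the naturality of $\phi$.

*Step 2: there are a test object $Z_0$ and a class $x_0\in\pi_0^G(Z_0\wedge X)$ such that $f\mapsto f_*x_0$ is injective on $[X,Y]^G$.*

Test objects are closed under finite sums. So it suffices to find finitely many classes $x$ for which the maps $f\mapsto f_*x$ have trivial common kernel. If $f$ has infinite order, the rational generating hypothesis [GM] gives an $x$ such that $f_*x$ has infinite order. Since $[X,Y]^G$ is finitely generated, finitely many classes have a finite common kernel. By part (1), finitely many more make it trivial.

*Step 3.* Choose $f$ with $f_*x_0=\phi(x_0)$. Given any $x$, apply Step 1 to the pair $(x_0,x)$. This gives a map $f'$ that agrees with $\phi$ on both classes. By Step 2, $f'=f$. Hence $\Pi f=\phi$. ∎

## 7. Recovering a finite spectrum from its zeroth space

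For a finite group $A$, the space $\operatorname{Map}(BA,\Omega^\infty X)$ depends only on the space $\Omega^\infty X$. We use the Segal conjecture to find a high suspension of $X$ in such mapping spaces. In high degrees, a short range of the Postnikov tower of a space is canonically a spectrum.

Fix $p$. Until the last step, also fix $j\geq1$ and put
$$k=3j,\qquad a=2j+1,\qquad b=4j,\qquad q=p^k.$$

**Step 1: the stable range.** For a pointed space $W$, let
$$w(W)=(\tau_{\le b}\Sigma^\infty\tau_{\geq a}W)^\wedge_p .$$
Since $b=2a-2$, the Freudenthal theorem shows that the counit gives a natural equivalence $w(\Omega^\infty Z)\simeq(\tau_{[a,b]}Z)^\wedge_p$ for every spectrum $Z$. If each $\pi_nZ$ has bounded $p$-power torsion, the right side is $\tau_{[a,b]}(Z^\wedge_p)$.

Let $A$ be a finite abelian $p$-group. By (2.1) and (2.2), there is a map
$$\bigvee_{H\le A}B(A/H)_+\longrightarrow D(BA_+) \tag{7.1}$$
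that is an equivalence after $p$-completion. Its $H$-component is the norm $B(A/H)_+\to D(B(A/H)_+)$ followed by inflation.

We have $D(BA_+)=\mathbb S\vee D(BA)$, and $D(BA)$ is already $p$-complete. So for finite $X$, the homotopy groups of $D(BA_+)\wedge X$ have bounded $p$-power torsion. Therefore, naturally in $A$ and $X$,
$$w\operatorname{Map}(BA,\Omega^\infty X)\simeq\tau_{[a,b]}\big(D(BA_+)^\wedge_p\wedge X\big). \tag{7.2}$$
Here the mapping space consists of unbased maps and is pointed by the constant map.

**Step 2: removing the summands with $H\ne0$.** Let $\mathcal W$ be the ring of Witt vectors of $\mathbb F_q$. Put
$$T=\mathcal W\otimes\mathbb Q_p/\mathbb Z_p,\qquad T_r=T[p^r]\cong(\mathbb Z/p^r)^k.$$
Let $\mu\le\mathbb F_q^\times$ be the kernel of the norm to $\mathbb F_p^\times$. It is cyclic of order $1+p+\dots+p^{k-1}$, and it acts on $T$ through Teichmüller lifts.

Consider the poset of subgroups $N\le T_1$, with an arrow $N'\to N$ when $N\subseteq N'$. For a diagram $F$ of spectra on this finite poset, put
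$$\operatorname{cof}F=\operatorname{cofib}\Big(\operatorname*{colim}_{N\neq0}F(N)\to F(0)\Big).$$
Define
$$C_r(W)=\operatorname{cof}\big(N\mapsto w\operatorname{Map}(B(T_r/N),W)\big),\qquad
E_r=\operatorname{cof}\big(N\mapsto D(B(T_r/N)_+)^\wedge_p\big).$$
Restriction along $T_r\subset T_{r+1}$ makes both into towers of $p$-complete spectra with $\mu$-action.

Let $X$ be finite, and let $F(N)=D(B(T_r/N)_+)^\wedge_p\wedge X$. By (7.1),
$$\pi_nF(N)=\bigoplus_{N\subseteq H\le T_r}\pi_n\big(B(T_r/H)_+\wedge X\big)\otimes\mathbb Z_p,$$
and the maps in the diagram are the inclusions of summands.

Restrict to the subposet of nonzero $N$. The summand indexed by $H\neq0$ is left Kan extended from the single object $H\cap T_1\neq0$. So its colimit is that summand, and its higher derived colimits vanish. The spectral sequence for the homotopy colimit therefore collapses, and $\pi_n\operatorname{cof}F$ is the summand $H=0$.

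The same computation applies to $\tau_{\ge a}F$ and $\tau_{[a,b]}F$. Using (7.2) and the maps $F\leftarrow\tau_{\ge a}F\to\tau_{[a,b]}F$, we obtain an equivalence of towers with $\mu$-action
$$C_r(\Omega^\infty X)\simeq\tau_{[a,b]}(E_r\wedge X), \tag{7.3}$$
natural in $X$.

Taking $X=\mathbb S$ also shows that the norm gives an equivalence $(BT_{r+})^\wedge_p\simeq E_r$. Up to homotopy, this equivalence commutes with each element of $\mu$ and identifies $E_{r+1}\to E_r$ with the transfer.

**Step 3: isolating a sphere.** Put $E=(\lim_rE_r)^{h\mu}$. We claim that $H^n(E;\mathbb F_p)$ is $\mathbb F_p$ for $n=k$, and is zero for all other $n<3k$.

The order of $\mu$ is prime to $p$. So by Lemma 2.5,
$$H^*(E;\mathbb F_p)=\big(\operatorname{colim}_rH^*(T_r;\mathbb F_p)\big)^\mu,$$
where the colimit is along corestrictions. Let $U=\operatorname{Hom}_{\mathbb F_p}(\mathbb F_q,\mathbb F_p)$. For $r\geq2$ there is a $\mu$-equivariant isomorphism
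$$H^*(T_r;\mathbb F_p)\cong\Lambda^*(U)\otimes\operatorname{Sym}^*(U).$$
The exterior generators have degree $1$. The polynomial generators have degree $2$ and are Chern classes of characters of $T$, so corestriction is $\operatorname{Sym}^*(U)$-linear.

For $\mathbb Z/p^r\subset\mathbb Z/p^{r+1}$, corestriction is zero on $H^0$ and bijective on $H^1$. By the Künneth formula, the colimit is therefore $\Lambda^k(U)\otimes\operatorname{Sym}^*(U)$. The group $\mu$ acts trivially on $\Lambda^k(U)$, because its elements have norm one.

The space $U\otimes\mathbb F_q$ has a basis $y_0,\dots,y_{k-1}$ such that $\zeta\in\mu$ multiplies $y_i$ by $\zeta^{-p^i}$. A monomial $\prod y_i^{n_i}$ is invariant exactly when $1+p+\dots+p^{k-1}$ divides $\sum n_ip^i$.

Consider a nonconstant invariant monomial of least degree. Replacing $y_i^p$ by $y_{i+1}$, with indices mod $k$, preserves invariance and lowers the degree. So all $n_i<p$. Then $\sum n_ip^i=c(1+p+\dots+p^{k-1})$ with $1\le c\le p-1$, and every $n_i$ equals $c$. Thus the monomial has cohomological degree at least $2k$. This proves the claim.

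The spectrum $E$ is bounded below and $p$-complete. By the claim and the Hurewicz theorem, we can choose a map $\Sigma^k\mathbb S^\wedge_p\to E$ whose cofibre is $3k$-connective. Define
$$\Xi_j(W)=\Sigma^{-k}\big(\lim_rC_r(W)\big)^{h\mu}.$$
The spectra $E_r\wedge X$ have finitely generated $\mathbb Z_p$-modules as homotopy groups, so the limit commutes with the truncation in (7.3). So does $(-)^{h\mu}$. We obtain a natural map
$$\tau_{[1-j,\,j]}X^\wedge_p\longrightarrow\tau_{[1-j,\,j]}(\Sigma^{-k}E\wedge X)\simeq\Xi_j(\Omega^\infty X). \tag{7.4}$$
It is an equivalence whenever $X$ is $(1-j)$-connective, and hence for all large $j$.

**Step 4: letting $j$ grow.** Choose a nonprincipal ultrafilter $\mathcal U$ on the positive integers. Write $\prod_{\mathcal U}Z_j=\operatorname{colim}_{I\in\mathcal U}\prod_{j\in I}Z_j$. The homotopy groups of this spectrum are the ultraproducts of those of the $Z_j$. Define
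$$\Xi(W)=\Big(\prod\nolimits_{\mathcal U}\Xi_j(W)\Big)^\wedge_p .$$
For finite $X$, all the natural maps
$$\prod\nolimits_{\mathcal U}X^\wedge_p\longleftarrow\prod\nolimits_{\mathcal U}\tau_{\geq1-j}X^\wedge_p\longrightarrow\prod\nolimits_{\mathcal U}\tau_{[1-j,j]}X^\wedge_p\longrightarrow\prod\nolimits_{\mathcal U}\Xi_j(\Omega^\infty X)$$
are equivalences, the last by (7.4). The diagonal $X^\wedge_p\to\prod_{\mathcal U}X^\wedge_p$ is an equivalence mod $p$, because each $\pi_n(X/p)$ is finite. Hence $\Xi(\Omega^\infty X)\simeq X^\wedge_p$, naturally in $X$.

For the two consequences, apply $\Xi$ to $\Omega^m\Omega^\infty X=\Omega^\infty\Sigma^{-m}X$. Maps and homotopies into an infinite loop space can be made pointed by translation. This gives (2). For (1), note that $\Xi(*)=0$ and that $[X,Y]$ injects into $\prod_p[X^\wedge_p,Y^\wedge_p]$. This proves Theorem C. ∎

## 8. Groups of positive dimension

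**The map.** Let $\dim G>0$. The ring $H^*(BG;\mathbb Q)$ consists of the invariants of a finite group acting on a polynomial ring in at least one variable. So there is a class $c\in H^d(BG;\mathbb Z)$ of infinite order with $d>0$.

Embed $G$ in a unitary group. Let $M$ be a $d$-connected complex Stiefel manifold on which $G$ acts freely, and let $m=\dim M$. Put $B=(M\times M)/G$. The image $c_B\in H^d(B;\mathbb Z)$ of $c$ has infinite order.

After replacing $c$ by a multiple, $c_B$ is the Hurewicz image of a stable map $B_+\to S^d$. Regard this as a $G$-map $M_+\wedge M_+\to S^d$, and let
$$f_0\colon M_+\to\Sigma^dD(M_+)$$
be its adjoint. Let $f_p$ be the composite of $f_0$ with the map to $\Sigma^dD(M_+)/p$. The class $c_B$ shows that $f_0$ is rationally nonzero. It also shows that $f_p\neq0$ for large $p$, since $c_B$ is then nonzero mod $p$.

**Its fixed points.** Let $H\le G$ be closed, and let $L=S^{-W}$ with $W\in RO(H)$. After an integer shift, we may assume that $W$ has virtual dimension zero. The map $(L\wedge f_0)^H$ has the form $A\to A'$, where
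$$A=(L\wedge M_+)^H,\qquad A'=\Sigma^d(L\wedge D(M_+))^H .$$
By the Adams isomorphism, $A$ is the Thom spectrum of a virtual bundle of rank $\dim H$ over the closed manifold $M/H$. So $A$ is finite, with cells in dimensions from $\dim H$ to $m$. The spectrum $\Sigma^{-d}A'$ is dual to a Thom spectrum of rank zero over $M/H$. So $A'$ is $(-m)$-connective.

**Claim.** *The map $A\to A'$ is zero on homology with coefficients in $\kappa$, for $\kappa=\mathbb Q$ or $\mathbb F_p$.*

*Proof.* Let $R$ be the Eilenberg–Mac Lane spectrum of $\kappa$, with trivial action. For a free finite $H$-spectrum $Y$ we have $R\wedge Y^H\simeq(R\wedge Y)^{hH}$, as one checks on $Y=H_+$.

In $R$-modules with $G$-action, $R\wedge f_0$ is the composite
$$R\wedge M_+\to R\xrightarrow{\ c\ }\Sigma^dR\to\Sigma^dR\wedge D(M_+),$$
because both maps are adjoint to the image of $c_B$ in $H^d(B;\kappa)$. Smash with $L$ and take homotopy fixed points. This factors $R\wedge A\to R\wedge A'$ as
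$$R\wedge A\xrightarrow{\ \epsilon\ }(R\wedge L)^{hH}\xrightarrow{\ c\ }\Sigma^d(R\wedge L)^{hH}\to R\wedge A'.$$
The source of $\epsilon$ has homotopy in degrees $\geq\dim H$, and its target has homotopy in degrees $\le0$. There are three cases.

- If $\dim H>0$, then $\epsilon$ is zero on homotopy groups.
- Suppose $H$ is finite and $|H|=0$ in $\kappa$. Only degree zero matters. There $\epsilon$ factors through the norm $H_0(H;\kappa^w)\to H^0(H;\kappa^w)$, where $w$ is the orientation character of $W$. This norm is multiplication by $\sum_hw(h)$, which is zero in $\kappa$.
- If $H$ is finite and $|H|$ is invertible in $\kappa$, then $c$ restricts to zero, since $H^d(BH;\kappa)=0$. ∎

**Proof of Theorem D.** Taking $\kappa=\mathbb Q$ shows that the rationalization of $f_0$ is the required rational example.

For the integral example, choose $p$ so large that $f_p\ne0$ and $2p-3>2m$. This choice does not depend on $H$ or $W$. The fibre of $\mathbb S/p\to H\mathbb F_p$ is $(2p-3)$-connective. Since $A$ has dimension at most $m$ and $A'$ is $(-m)$-connective, the map
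$$[A,A'/p]\longrightarrow[A,H\mathbb F_p\wedge A']=\operatorname{Hom}\big(H_*(A;\mathbb F_p),H_*(A';\mathbb F_p)\big)$$
is injective. By the claim, $(S^{-W}\wedge f_p)^H$ is null for every $H$ and $W$. In particular, $\pi_W^H(f_p)=0$. ∎
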